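\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,latexsym}

\newcommand{\pf}{\smallskip\noindent{\it Proof : }}
\newcommand{\pff}{$\hfill\square$\smallskip}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{{\cal F}}
\newcommand{\Sc}{{\cal S}}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\size}{\operatorname{size}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}

\title{Gowers' dichotomy fails for quotient spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Banach space is {\em quotient indecomposable} if none of its quotients is the
direct sum of two infinite dimensional subspaces. We construct a separable Banach
space with no infinite dimensional quotient which has an unconditional basis or is
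quotient indecomposable. Its dual contains neither an unconditional basic sequence
nor a weak$^*$ closed hereditarily indecomposable subspace. No such example can
have separable dual or non-trivial type.
\end{abstract}

\section{Introduction}

Banach spaces are real. Subspaces are closed, and subspaces and quotients are
infinite dimensional unless we say otherwise. A space is {\em decomposable} if it
is the topological direct sum of two subspaces, and {\em hereditarily
indecomposable (HI)} if none of its subspaces is decomposable. Gowers and Maurey
\cite{GM} built the first HI space, and Gowers \cite{G2} showed that such spaces
are the only obstruction to finding unconditional basic sequences.

\begin{theo}\label{gowers}(Gowers) Every Banach space has a subspace which has an
unconditional basis or is HI.
\end{theo}

Ferenczi \cite{F} extended this to quotients of subspaces. His second alternative
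says that $Y/Z$ is HI whenever the kernel $Z$ is a sum of successive finite
dimensional blocks, and he asked (\cite{F}, Question 22) whether this restriction
on the kernels can be removed. Argyros and Beanland (\cite{AB}, Question 1) asked
for a dichotomy using quotients alone, with HI as the second alternative. This
paper is about the dichotomy for quotients which is dual to Theorem \ref{gowers}.

\subsection{The dichotomy for quotients}

A space is {\em quotient indecomposable (QI)} if none of its quotients is
decomposable. This property passes to quotients, as the HI property passes to
subspaces, and it excludes an unconditional basis. The map
$X\to X/Z_1\oplus X/Z_2$ is onto exactly when $Z_1^\perp+Z_2^\perp$ is a
topological direct sum. So $X$ is QI if and only if no two weak$^*$ closed
subspaces of $X^*$ form such a sum. The dual form of Gowers' dichotomy for a space
$X$ reads:
$$X \text{ has a quotient which has an unconditional basis or is QI.}\eqno{(*)}$$
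We consider separable spaces, since in general even the existence of a separable
quotient cannot be proved in ZFC \cite{O}. For reflexive spaces $(*)$ is Theorem
\ref{gowers} applied to $X^*$. It holds much more widely.

\begin{prop}\label{positive} A separable space with separable dual, or with
non-trivial type, satisfies $(*)$.
\end{prop}

\pf Suppose $X$ is separable and fails $(*)$. By \cite{JR} it has a quotient $E$
with a basis, which may be taken shrinking if $X^*$ is separable. A block sequence
of the coordinate functionals is the sequence of coordinate functionals of a basis
of a further quotient. So by Theorem \ref{gowers} we may assume that the closed
span $S$ of the coordinate functionals is HI. If no weak$^*$ closed subspace of
$E^*$ formed a direct sum with $S$, each would contain an arbitrarily small
perturbation of a subspace of $S$, and $E$ would be QI. Hence some quotient $E_1$
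of $E$ has a dual which forms a direct sum with $S$. In particular the basis is
not shrinking, and $X^*$ is not separable.

Moreover $S^\perp\subset E^{**}$ maps onto $E_1^{**}$. As $S$ is norming,
$S^\perp$ embeds into $R(E)=E^{**}/E$. So $E_1$, which again fails $(*)$, is
isomorphic to a quotient of a subspace of $R(X)$. The operation $R$ preserves
embeddings and quotient maps, so $R^k(X)\neq0$ for every $k$. By a theorem of
Davis, Johnson and Lindenstrauss \cite{DJL}, this implies that $X$ contains the
spaces $\ell_1^n$ uniformly. \pff

Our main result is that $(*)$ is false in general.

\begin{theo}\label{main} There exists a separable Banach space $X$ such that

i) $X^*$ contains no unconditional basic sequence,

ii) every quotient of $X$ has a decomposable quotient.

\noindent In particular no quotient of $X$ has an unconditional basis or is QI.
\end{theo}

Thus in a dual space the subspace given by Gowers' theorem cannot always be chosen
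weak$^*$ closed. The proof of Proposition \ref{positive} shows that a version of
$(*)$ restricted to blocks always holds: every separable space has a quotient with
a basis which is unconditional or whose coordinate functionals span an HI space.
Theorem \ref{main} says that this restriction cannot be removed, so the analogue
of Ferenczi's question for quotients has a negative answer. We do not settle his
question for quotients of subspaces; see Section 3.

\subsection{The method}

In each subspace of $X^*$ we find functionals $g_n$, almost biorthogonal to
vectors $y_n$, with two properties. First, for a partition of $\N$ into infinite
sets $I_\tau$, the sums $b_\tau=\sum_{n\in I_\tau}g_n$ are bounded. Second, a
multiple of
$$f\mapsto\sum_\tau\Big(\lim_{n\in I_\tau}f(y_n)\Big)b_\tau$$
is a bounded projection $Q$. Its range is weak$^*$ closed and it kills every
$g_n$. This gives the direct sum needed for ii).

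The range of $Q$ must contain such sequences again, so the $g_n$ may have infinite
support and can only be coded progressively. To make $Q$ bounded we close the unit
ball of $X$ under operations called {\em lifts}, which replace a vector by far away
averages of the $y_n$. Each new $b_\tau$ must then be bounded on all iterated
lifts. We achieve this by choosing the new $g_n$ to be asymptotic eigenvectors of
all the projections $Q$ at once.

Several ingredients are borrowed. Coding goes back to Maurey and Rosenthal
\cite{MR} and \cite{GM}, and infinite coded sequences to Gowers \cite{G1}. The
closest constructions are the hereditarily James tree spaces of Argyros,
Arvanitakis and Tolias \cite{AAT} and the dual method of Argyros and Motakis
\cite{AM}; our balanced sums are a variant of the conditional averages of
\cite{AM}. The estimates of Section 2.3 follow the scheme of Schlumprecht \cite{S}
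and Argyros and Deliyanni \cite{AD}. Projections defined by limits at infinity
appear in Lindenstrauss' construction \cite{L}, and our condition on predecessors
is modelled on Hagler's tree space \cite{H}.

\section{Proof of the theorem}

\subsection{The space}

The Schreier family $\Sc_0$ consists of the sets with at most one element, and
$\Sc_{n+1}$ of the unions of $q$ successive sets of $\Sc_n$ whose elements are at
least $q$. These families are hereditary and spreading. A union of successive sets
of $\Sc_n$ whose minima form a set of $\Sc_m$ is in $\Sc_{n+m}$. The word
``successive'' may be dropped from the definition \cite{ADKM}. Every infinite set
carries probability vectors with support in $\Sc_n$ which give uniformly small
mass, as small as we wish, to the sets of $\Sc_{n-1}$ (\cite{AT}, Proposition 2.3).

Put $\kappa=1/16$, $c=10^{-3}$ and $a_d=2^{-d}(d+1)^{-2}$ for $d\geq0$. Since
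$\sum_{r=1}^d(\frac1r+\frac1{d+1-r})^2<7$,
\begin{equation}\label{conv}
\sum_{r=1}^d a_{r-1}a_{d-r}\leq14a_d .
\end{equation}
For a large integer $A$ put
$$m_j=2^{Aj^2},\qquad \eps_j=2^{-Aj/2},\qquad n_j=10^{j+1},\qquad
\phi(N)=m_{N+3}^2.$$
The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. They do not
depend on $A$, which is taken large compared with them.

Fix $\iota:\N\to\N$, taking each value infinitely often, with $\iota(n)\leq n$. Fix
an injection $\#$ of the set of all finite nested arrays of rationals into $3\N$,
such that $\#t$ exceeds every integer occurring in $t$. Call $j$ {\em free} if
$j\equiv2 \pmod 3$. To each free $j$ assign a finite set $E_j$ of arrays, so that
every finite set is assigned infinitely often.

We define simultaneously certain finite symbolic objects: terms, chains, codes and
lifts. The definition is by induction on size. Whether a term, chain or lift of
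size $N$ is allowed depends on its constituents and on the codes $t$ with
$\#t\leq N$. The definition of these codes involves only objects of size less
than $N$.

\medskip\noindent{\bf Terms.} A {\em term} is either a unit vector $e_p$, of size
$p$, or a symbol $u=\langle j,s\rangle$, where $j=w(u)\in\N$ is the {\em label} of
$u$ and $s$ is a chain. Its size is then $\max(j,\size s)$. A {\em chain} is an
expression $\La_\sigma z$, where $\sigma$ is a possibly empty word of lifts and $z$
is a term or a sum of multiples of chains. The permitted terms and chains are
listed below. The {\em depth} $d(u)$ is the length of the word of $s$.

Carrying out the sums and lifts in a chain gives a formal linear combination of
terms, its {\em expansion}. Terms and their combinations have {\em values} in
$c_{00}$, defined by $\langle j,s\rangle=s/m_j$. We use the same letter for a chain,
its expansion and its value. We record the subterms of a term by the formal
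combinations
$$\mu_{e_p}=0,\qquad \mu_{\langle j,s\rangle}=\langle j,s\rangle+\mu_s/m_j,$$
extended linearly, and we write $\mu_x(v)$ for the coefficient of $v$ in $\mu_x$.

\medskip\noindent{\bf Codes.} Consider an array
$t=(N_0,(j_n,y_n,g_n,N_n)_{1\leq n\leq r})$ with $r\geq0$, and put $N(t)=N_r$. Here
$N_0\in\N$, $y_n$ is a term of label $j_n$, depth $0$ and size at most $N_n$, and
$g_n\in\Q^{N_r}$ vanishes on $[1,N_{n-1}]$. Let $t|n$ be obtained by keeping the
first $n$ entries and restricting the functionals to $[1,N_n]$. For a term $u$ of
size at most $N(t)$, let $\rho^t(u)$ be $g_n(u)$ truncated to
$[-a_{d(u)},a_{d(u)}]$ if $w(u)=j_n$, and $0$ if $u$ has none of the labels $j_n$.
Extend $\rho^t$ linearly to formal combinations. The array $t$ is a {\em code} if,
for $1\leq n\leq r$, $t|(n-1)$ is a code, $j_n=\#(t|(n-1))$, and the following hold.

\smallskip
(C1) $g_n(y_n)=\kappa$ and $\sum_{m<n}|g_m(y_n)|\leq2^{-n}$.

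(C2) $|g_n(x)-\sum_{w(v)=j_n}\mu_x(v)\rho^t(v)|\leq\eps_{j_n}$ for every term $x$ of
size at most $N(t)$.

(C3) For every word $\sigma$ of length $d\geq1$ and size at most $N(t)$ there is a
set of at most $8d$ integers, the {\em cuts}, with this property. For each interval
$I$ containing no cut there is $\lambda$, $|\lambda|\leq28ca_d$, such that
$$|\rho^t(\La^0_\sigma v)-\lambda\rho^t(v)|\leq\eps_{w(v)}$$
for all terms $v$ in the domain of $\sigma$ whose label and size lie in $I$.

\smallskip
If $t$ is a code of length $r$, the integer $\#t$ and the terms $u$ with this label
are {\em special}. Their {\em predecessors} are $j_1,\dots,j_r$ and their
{\em index} is $i(u)=\iota(r+1)$. We write $\rho^t_\tau$ for $\rho^t$ with only the
terms of index $\tau$ counted. A {\em stream} is an infinite array $\gamma$, with
$g_n\in\Q^{\N}$, all of whose restrictions $\gamma|n$ are codes. We put
$N(\gamma)=\infty$ and denote the set of streams by $\Gamma$. A code or stream
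which has $\#t$ among its labels extends $t$. So distinct streams share only
finitely many labels.

\medskip\noindent{\bf Lifts.} A {\em lift} $\La$ is given by a code $t$, an integer
$r\geq1$ less than its length, and sets $A_1,\dots,A_r$. Its {\em threshold} is
$N=N_r$, its {\em key} is $j_{r+1}$ and its size is $\#t$. Each $A_\tau$ consists of
$L=\phi(N)$ integers $n>L$, at most the length of $t$, with $\iota(n)=\tau$. The
sets are interlaced: in any interval their cardinalities differ by at most one.
The terms $y_n$, $n\in\bigcup A_\tau$, form the {\em frame} of $\La$, and
$Y_\tau=L^{-1}\sum_{n\in A_\tau}y_n$. The domain of $\La$ consists of the objects
of size at most $N$. On it we define, linearly,
$$\La e_p=\La^0e_p=0,\qquad \La^0\langle j,s\rangle=\langle j,\La s\rangle,\qquad
\La u=\La^0u+c\,\rho^t(u)\,Y_{i(u)} .$$
The last summand is absent unless $w(u)$ is a label of $t$. We call its terms
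{\em attached}. They have the same index as $u$, and $w(u)$ is one of their
predecessors. If a code or stream $\gamma$ contains a label of the frame, then it
contains the key, and so $\rho^\gamma=\rho^t$ on the domain of $\La$.

A {\em word} is a sequence $\sigma=(\La_1,\dots,\La_d)$ in which the size of each
lift is at most the threshold of the next. It has the threshold and domain of
$\La_1$ and the size of $\La_d$. The empty word has infinite threshold. We write
$\La_\sigma=\La_d\cdots\La_1$ and $\La^0_\sigma=\La^0_d\cdots\La^0_1$, and use
$\La_{<r}$, $\La_{>r}$, $\La^0_{(r,e]}$, etc. for subwords. The code and averages of
$\La_r$ are $t_r$ and $Y^r_\tau$. In a chain $\La_\sigma z$, $z$ must be in the
domain of $\sigma$. The size of the chain is that of $\sigma$, or that of $z$ if
$\sigma$ is empty. Applying a further lift to a chain lengthens its word.

\medskip\noindent{\bf Chains.} The class $\F_0$ consists of the chains
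$\La_\sigma u$ with $u$ a term; $u$ is the {\em root} of this chain. The roots of a
sum, lifted or not, are those of its summands. A chain or sum is {\em $j$-beyond
$M$} if its roots satisfy the following. All their labels, and the positions of the
unit vectors among them, exceed $M$; each index is at most $j$ or greater than $M$;
and the special roots of index at most $j$ have the same predecessors in $[1,M]$.
The terms in the expansion then satisfy the same conditions.

For $j\geq1$, the class $\F_j$ consists of $\F_{j-1}$ and of the chains
$$\La_\sigma\sum_{l=1}^q\theta_ls_l,\qquad s_l\in\F_{j-1},\quad
\theta_l\in\Q\cap[-1,1],$$
equipped with {\em markers} $\{p_1<\dots<p_q\}\in\Sc_{n_j}$. We require that
$\size s_l\leq p_l$ and that $\sum_{l'>l}\theta_{l'}s_{l'}$ be $j$-beyond $p_l$. The
size of the sum is $p_q$. We also require one of two conditions.

\smallskip
(B) The sum is {\em balanced}: $|\sum_{l\in I}\theta_l\rho^t_\tau(s_l)|\leq4$
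whenever $t$ is a code with $\#t\leq p_q$, $\tau\leq j$, and $I$ is an interval on
which $p_l\leq N(t)$.

(D) $j$ is free and $\sigma$ has length at least $q$.

\smallskip\noindent
Restricting the sum to an interval of values of $l$ gives again a chain of $\F_j$.
Finally, the permitted terms $\langle j,s\rangle$ are those with $s\in\F_j$ such that

\smallskip
-- if $j\equiv0\pmod3$, the labels of the roots of $s$ exceed $j$;

-- if $j\equiv1\pmod3$, then $s=\La_\sigma\sum_l\theta_lu_l$, where the $u_l$ are
terms with free labels greater than $j$, and $u_1,\dots,u_{l-1}\in E_{w(u_l)}$ for
each $l$.

\smallskip\noindent
There is no condition when $j$ is free. All these classes are stable under lifts.
View a term as a tree whose immediate successors are the terms in the expansion of
its chain. Then $\La^0$ erases unit vectors and grafts finitely many trees $y_n$.
So all trees are finite, and values are well defined.

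\medskip
Let $X$ be the completion of $c_{00}$ under the gauge of the absolutely convex hull
of the values of all terms. By i) below, this gauge lies between the $\ell_\infty$
and $\ell_1$ norms. So $X^*$ is the space of sequences $f$ with
$\norm f=\sup_u|f(u)|<\infty$. Using a free label, we see that
$\norm s\leq m_{j+2}$ for $s\in\F_j$.

A formal combination is {\em reduced} if each label and each unit vector occurs in
it at most once, with a coefficient of modulus at most $1$. It has size at most $M$
if all its terms do. Its {\em mass} is the sum of the moduli of its coefficients.

\begin{lemm}\label{basic}
i) Chains, and the sums occurring in them, have reduced expansions. If $x$ is
reduced of size at most $M$, then $\sum_{w(v)=j}|\mu_x(v)|\leq2$ for each $j$, and
the value of $x$ is supported on $[1,M]$ with coordinates bounded by $2$. Terms
have coordinates bounded by $1$.

ii) For a word $\sigma$ of length $d\geq1$ and a term $u$ of index $\tau$,
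\begin{equation}\label{att}
\La_\sigma u-\La^0_\sigma u
=c\sum_{r=1}^d\rho^{t_r}(\La_{<r}u)\,\La^0_{>r}Y^r_\tau
=c\sum_{r=1}^d\rho^{t_r}(\La^0_{<r}u)\,\La_{>r}Y^r_\tau ,
\end{equation}
and $|\rho^t(\La_{<r}u)|\leq2a_{r-1}$ for any code or stream $t$. So (\ref{att}) has
mass at most $4c$. For every formal combination $x$ we have, in $c_{00}$,
\begin{equation}\label{val}
\La_\sigma x=\sum_v\mu_x(v)(\La_\sigma v-\La^0_\sigma v).
\end{equation}

iii) Let $x$ be reduced of size at most $M$. If $\sigma$ has threshold at least $M$
and length at least $\phi(M)$, then $\norm{\La_\sigma x}\leq1/m_{M+3}$.
\end{lemm}

\pf i) The summands of a sum use disjoint sets of labels and positions. A lift
keeps the old labels and adds new ones with coefficients at most $N/L$. The other
statements follow by induction on the tree, since $1+\sum_j2/m_j\leq2$.

ii) The two formulas sort the attached terms according to the last, respectively
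the first, lift which made an attachment. The estimate follows by induction from
the first formula and (\ref{conv}). Formula (\ref{val}) follows by induction on the
tree.

iii) Choose a free $j\in[M,M+2]$, and let $\tau\leq M$ and $r<d$. By (D), applying
$\La_{>r}$ to a sum of at most $d-r$ terms of $Y^r_\tau$, with the markers $N_n$,
gives a chain of $\F_j$. Hence
$\norm{\La_{>r}Y^r_\tau}\leq m_{M+2}(\frac1{d-r}+\frac1{\phi(M)})$. Use this for
$r\leq d/2$, and the bound $2$ for $r>d/2$, in (\ref{val}) and the second formula of
(\ref{att}). \pff

\begin{lemm}\label{Rbound} There are integers $R_j\leq2^{C(j+1)^2}$ with the
following property. Let $\gamma$ be a code or a stream, $\tau\in\N$ and
$J\leq\infty$. Let $\rho$ be $\rho^\gamma_\tau$ with only the labels up to $J$
counted. Then $|\rho(s)|\leq R_j$ for all $s\in\F_j$ of size at most $N(\gamma)$.
\end{lemm}

\pf Fix a word $\sigma$ of length $d$. Apply $\rho$ to the first formula of
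(\ref{att}). If $\rho(\La^0_{>r}Y^r_\tau)\neq0$, then $\rho^{t_r}_\tau=\rho$ on the
domain of $\La_r$. So by induction and (\ref{conv}),
\begin{equation}\label{pure}
\rho(\La_\sigma x)=\sum_{e=0}^d\xi_e\,\rho(\La^0_{\leq e}x),\qquad
|\xi_e|\leq a_{d-e},
\end{equation}
with $\xi_e$ independent of $x$. Put
$\omega_j(d)=\sup_{e\geq d}7\cdot2^{-e}(40(e+1)^2)^j$. We claim that if
$s=\La_\sigma z\in\F_j$, and an interval $I$ contains the size of $z$ and the labels
of its roots, then
$$|\rho(s)|\leq\omega_j(d)+2\sum_{w\in I}\eps_w .$$
This implies the lemma. For $j=0$ it follows from (\ref{pure}) and (\ref{conv}).

Let $z=\sum\theta_ls_l$ be formed at level $j$. If $\tau>j$, at most one $s_l$ has
terms of index $\tau$, and in case (D) there are at most $d$ summands. In both cases
we apply the claim to each $\La_\sigma s_l$, with the interval
$I\cap(p_{l-1},p_l]$, where $p_0=0$.

Otherwise mark the cuts of the $d$ initial subwords of $\sigma$, the number $J$,
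and the numbers $j_n$ and $N_{n-1}$, where $j_n$ is the last label of $\gamma$ not
exceeding $p_q$. At most $8d^2+3$ of the intervals $(p_{l-1},p_l]$ are marked, and we
apply the claim to the corresponding summands. The others form at most $8d^2+4$
runs. The sum $z'$ of a run either has no label counted by $\rho$, or is covered
by (B) for the code $\gamma|(n-1)$. So $|\rho(z')|\leq4$. By (C3) and (\ref{pure}),
$|\rho(\La_\sigma z')|\leq28\cdot2^{-d}+2\sum\eps_w$, the sum being over the labels
of $z'$. Adding these bounds proves the claim. \pff

\subsection{Limits along streams}

A sequence $(s_k)$ in $\F_j$ {\em escapes} if, for each $M$, $s_k$ is $j$-beyond $M$
for large $k$. After passing to a subsequence there is then a set $P\subset\N$ such
that, for each $M$ and large $k$, the predecessors of the special roots of $s_k$ of
index at most $j$ agree with $P$ on $[1,M]$. If $P$ is infinite, it is the set of
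labels of a stream $\gamma$, and we say that $(s_k)$ escapes {\em towards $\gamma$}.
If $P$ is finite we use the same words for a dummy symbol $\gamma$, with
$\rho^\gamma=0$. Any sequence of terms whose labels or positions tend to infinity
has a subsequence which escapes in some $\F_j$.

Call $s_1,\dots,s_q\in\F_j$, with integers $p_0<\dots<p_q$, {\em lacunary for $P$} if
the following hold. Each $s_l$ has size at most $p_l$, is $j$-beyond $p_{l-1}$, and
the predecessors just mentioned agree with $P$ on $[1,p_{l-1}]$. If $P$ is finite,
$p_0>\max P$. If $P$ is infinite, then for each $l$ it has an element $\#t\leq p_l$
with $N(t)\geq\size s_l$. These conditions hold if the $s_l$ are taken far enough
along sequences escaping towards $\gamma$, and each $p_l$ is large enough.

\begin{lemm}\label{concat} Let $s_1,\dots,s_q\in\F_j$ be lacunary for $P$. Let
$j<j'\leq p_0$ and $\{p_1,\dots,p_q\}\in\Sc_{n_{j'}}$. Let $\theta_l\in\Q\cap[-1,1]$
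be such that, for $\tau\leq j$, $|\theta_l\rho^t_\tau(s_l)|\leq1$ for all codes $t$,
and $|\sum_{l\in I}\theta_l\rho^\gamma_\tau(s_l)|\leq3$ for all intervals $I$. Then
$\sum\theta_ls_l\in\F_{j'}$.
\end{lemm}

\pf Only (B) needs checking, and only for $\tau\leq j$. Given $t$ and $I$, let
$l^*$ be the last $l\in I$ with $\rho^t_\tau(s_l)\neq0$. The labels of $t$ agree with
$P$ on $[1,p_{l^*-1}]$. So $\rho^t_\tau(s_l)=\rho^\gamma_\tau(s_l)$ for $l<l^*$. \pff

\begin{lemm}\label{germ} For $f\in X^*$, $\gamma\in\Gamma$ and $\tau\in\N$, the limit
$$\beta_{\gamma,\tau}(f)=\kappa^{-1}\lim_{\iota(n)=\tau}f(y_n)$$
along the terms of $\gamma$ exists. If $(s_k)\subset\F_j$ escapes towards $\gamma$,
then
$$f(s_k)-\sum_{\tau\leq j}\beta_{\gamma,\tau}(f)\rho^\gamma_\tau(s_k)\to0,$$
the sum being $0$ for a dummy $\gamma$. For each $\tau$, the map
$f\mapsto(\beta_{\gamma,\tau}(f))_\gamma$ is a strictly singular operator into
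$c_0(\Gamma)$.
\end{lemm}

\pf Put $z_k=s_k-\kappa^{-1}\sum_{\tau\leq j}\rho^\gamma_\tau(s_k)y_{n(k,\tau)}$, where
$\iota(n(k,\tau))=\tau$ and each $n(k,\tau)$ is large enough in terms of $s_k$ and the
preceding ones. By Lemma \ref{concat}, every subsequence of $(z_k)$ has arbitrarily
long sums which, multiplied by $\kappa/R_j$, lie in $\F_{j+1}$. So $f(z_k)\to0$.
Taking the $s_k$ among the $y_n$ shows that the limits exist, and the second
statement follows.

Let $\gamma_k$ be distinct streams. We may assume that their label sets converge,
to that of a stream or dummy $\gamma\neq\gamma_k$. Choose a coded term $u_k$ of
$\gamma_k$, of index $\tau$, far enough out. Then $(u_k)$ escapes towards $\gamma$
and $\rho^\gamma(u_k)=0$. So $f(u_k)\to0$, and the operator maps into $c_0(\Gamma)$.
By Lemma \ref{concat} there are also arbitrarily large finite sets $G$ with
$\norm{\sum_{k\in G}\pm u_k}\leq m_{\tau+3}$ for all signs.

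If the operator were an isomorphism on a subspace, there would be a sequence
$(f_k)$ equivalent to the basis of $c_0$ with $|\beta_{\gamma_k,\tau}(f_k)|\geq1$, for
distinct $\gamma_k$. We may choose the $u_k$ so that $|f_k(u_k)|\geq\kappa/2$.
Averaging over signs bounds $\sum_{k\in G}|f_k(u_k)|$ independently of $G$, a
contradiction. \pff

Write $\beta^*_j(f)=\sup\{|\beta_{\gamma,\tau}(f)|:\gamma\in\Gamma,\ \tau\leq j\}$, for
$j\leq\infty$. Passing to escaping subsequences, we get two uniform versions of the
lemma. First,
\begin{equation}\label{far}
\lim_{M\to\infty}\sup\{|f(s)|: s\in\F_j \text{ is $j$-beyond } M\}
\leq jR_j\beta^*_j(f).
\end{equation}
Second, if a finite set $\Delta\subset\Gamma$ contains all $\gamma$ with
$|\beta_{\gamma,\tau}(f)|\geq\eta/2$, then
\begin{equation}\label{unif}
\Big|f(u)-\sum_{\gamma\in\Delta}\beta_{\gamma,\tau}(f)\rho^\gamma(u)\Big|\leq\eta
\end{equation}
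for all terms $u$ of index $\tau$ and sufficiently large label.

Let $g=g_n$ be a functional of a stream $\gamma$, and $w=j_n$. By (C2),
$\norm g\leq3$, $|g(v)-\rho^\gamma(v)|\leq2\eps_w$ if $v$ has label $w$, and
$|g(u)|\leq2\eps_w$ if $u$ has a larger label. Hence, for $v$ of label $w$,
\begin{equation}\label{gn}
\beta^*_\infty(g)\leq C\eps_w,\qquad
|g(\La_\sigma v)-\rho^\gamma(\La^0_\sigma v)|\leq4\eps_w .
\end{equation}

For $f\in X^*$ and a stream $\delta$ with functionals $g_n$ and labels $j_n$, put
$$Q_\delta f=\sum_n\beta_{\delta,\iota(n)}(f)\,g_n,\qquad
\hat Q_\delta f(x)=\sum_v\mu_x(v)\beta_{\delta,i(v)}(f)\rho^\delta(v).$$
The first sum is finite in each coordinate. The second is a linear function of the
formal combination $x$. Fix lifts $\La^{\delta,p}$, $p\in\N$, whose codes are
restrictions of $\delta$ and whose thresholds tend to infinity. Fix also a free
ultrafilter $\cal U$ on $\N$.

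\begin{lemm}\label{proj}
i) $Q_\delta$ is a bounded projection on $X^*$, with
$\beta_{\delta,\tau}(Q_\delta f)=\beta_{\delta,\tau}(f)$. We have
$c\kappa\hat Q_\delta f(x)=\lim_pf(\La^{\delta,p}x)$, and for $x\in\F_j$,
\begin{equation}\label{hat}
|Q_\delta f(x)-\hat Q_\delta f(x)|\leq m_{j+2}\sum_w\eps_w\beta^*_w(f).
\end{equation}

ii) For streams $\delta,\gamma$ there are $\pi=\pi(\delta,\gamma)\in[-56,56]$ and
$w_0=w_0(\delta,\gamma)$ with the following property. If $w>w_0$ is a label of
$\gamma$, $g$ is the corresponding functional, and $v$ is a term of label $w$, then
$$\Big|\lim_{p,\cal U}\rho^\gamma((\La^{\delta,p})^0v)-c\kappa\pi\rho^\gamma(v)\Big|
\leq\eps_w,\qquad |\hat Q_\delta g(v)-\pi\rho^\gamma(v)|\leq C\eps_w .$$
\end{lemm}

\pf i) The limit formula follows from (\ref{val}), and gives
$|\hat Q_\delta f(u)|\leq2\norm f/c\kappa$ for terms $u$. By (C2), (\ref{hat}) holds for
terms without the factor $m_{j+2}$. So $Q_\delta$ is bounded, and (\ref{hat}) follows by
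putting a free label on $x$. The rest follows from (C1).

ii) By (C3), $\gamma$ has at most $8$ cuts for each $\La^{\delta,p}$. Along $\cal U$
these sets converge pointwise to a finite set; let $w_0$ bound it. Let $c\kappa\pi$
be the limit of the multipliers of the maximal intervals without cuts which contain
$w_0+1$. The first estimate is then (C3), with $28ca_1=56c\kappa$. The second follows
from i) and (\ref{gn}). \pff

\subsection{Sparse sequences}

A bounded sequence $(f_k)$ in $X^*$ is {\em null} if it tends to $0$ coordinatewise
and $\beta^*_j(f_k)\to0$ for each $j$. Finite sums of strictly singular operators are
strictly singular, so every subspace contains a normalized null sequence.

A sequence $(f_k)_{k\geq1}$ in the unit ball, with integers $M_0\geq10$ and
$M_k\geq\phi(M_{k-1})^3$, is {\em sparse} if, with $\eta_k=1/m_{M_{k-1}}$,

\smallskip
-- $|f_k(e_p)|\leq\eta_k$ for $p\leq M_{k-1}$;

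-- $|f_k(s)|\leq\eta_k$ if $j\leq M_{k-1}$ and $s\in\F_j$ is $j$-beyond $M_k$.

\smallskip\noindent
The interval $(M_{k-1},M_k]$ is the {\em epoch} $k$, and $[1,M_0]$ is the epoch $0$. A
set $G$ of integers $k$ has {\em order $n$} if $\{M_k:k\in G\}\in\Sc_n$. Tails of
sparse sequences are sparse.

Given a null sequence in the unit ball, we shall choose $M_0,f_1,M_1,f_2,\dots$ in
this order, each $f_k$ far enough along the sequence and each $M_k$ large enough in
terms of the earlier choices. A property which can be ensured in this way is said to
hold for {\em sufficiently sparse} subsequences. Finitely many such properties can be
ensured together. By (\ref{far}), sparseness is one of them.

In a sparse sequence, $|f_k(u)|\leq\eta_k$ for each term $u$ of label greater than
$M_k$, unless $u$ is special with index in the epoch $k$. So
$\beta^*_{M_{k-1}}(f_k)\leq\eta_k/\kappa$. By (\ref{val}), if $x$ is reduced of size at
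most $M_{k-1}$ and $\sigma$ has threshold at least $M_k$, then
\begin{equation}\label{early}
|f_k(\La_\sigma x)|,\ |f_k(\La^0_\sigma x)|\leq3M_{k-1}\eta_k .
\end{equation}
We call a quantity {\em negligible} if it is $O(M_{k-1}^2\eta_k)$. We write $s^{>J}$
for the expansion of $s$ with the terms of label at most $J$ deleted.

\begin{lemm}\label{pattern} Let $(f_k)$ be sparse, $j\leq M_0$ and $s\in\F_j$.

i) The set $\{k:|f_k(s)|>2\}$ has order $2n_j$.

ii) Suppose that $|f_k(u)|\leq1/m_{w(u)}$ whenever $w(u)\leq M_{k-1}$. Let
$m_{J+1}\leq M_0$ and $\xi=2/m_{J+1}$. Then $\{k:|f_k(s^{>J})|>3\xi\}$ has order $2n_j$.
Those of its elements for which $M_{k-1}$ is at least the threshold of the word of
$s$ form a set of order $1$.
\end{lemm}

\pf We show by induction on $j$ that, outside a set of order $2n_j$, the two
quantities are at most $1$ and $2\xi$, up to $j+1$ negligible errors. Write
$s=\La_\sigma z$, let $N$ be the threshold and $d$ the length of $\sigma$, and discard
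the epoch containing $N$.

Consider first the $k$ with $M_{k-1}\geq N$. In case ii), the terms of $s$ with labels
in $(J,M_{k-1}]$ contribute at most $\xi$. The terms with labels greater than $N$
have total mass at most $N$ and indices at most $N$. So those with labels greater
than $M_k$ contribute negligibly. Those with labels in the epoch $k$ have mass at
most $\xi$, except for at most $NM_0$ values of $k$, which form a set of order $1$.

In case i), we may assume $d<\phi(N)$ by Lemma \ref{basic} iii). For each $r$, discard
the epochs containing the size of $\La_r$ or a number $N_n$ belonging to its frame.
If $\La_r$ has threshold $N'$, there are at most $N'\phi(N')+1$ such numbers, all
greater than $N'$. So we discard a set of order $2$ for each $r$, and of order $3$ in
all. Take a remaining $k$. If $\size s\leq M_{k-1}$, then $f_k(s)$ is negligible.
Otherwise let $\La_r$ be the first lift of size greater than $M_k$. Then
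$x=\La_{<r}z$ has size at most $M_{k-1}$. Apply (\ref{val}) and the second formula
of (\ref{att}) to $\La_{\geq r}x$. The attachments of the later lifts are negligible.
What remains is a combination, of mass at most $M_{k-1}$, of the chains
$\La_{>r}y_n$, with $y_n$ in the frame of $\La_r$ and coefficients at most $1/2$. With
at most one exception, $y_n$ has size at most $M_{k-1}$ or label greater than $M_k$,
and these contribute negligibly. The exception contributes at most $1$.

Now consider the $k$ with $M_k<N$. If $z$ is a term, discard the epochs containing its
label, position or index. Then the attached terms are negligible. So is
$\La^0_\sigma z$, unless its label is at most $M_{k-1}$, in which case it contributes at
most $1$, respectively $\xi$.

If $z=\sum\theta_ls_l$ is formed at level $j$, discard the epochs containing a marker,
a set of order $n_j$. For a remaining $k$, let $p_l$ be the first marker greater than
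$M_k$, if there is one. The earlier summands are negligible by (\ref{early}). The later
ones together form a chain which is $j$-beyond $M_k$. There remains
$\La_\sigma s_l\in\F_{j-1}$. Its exceptional set has order $2n_{j-1}$, and we need only
the epochs lying between $p_{l-1}$ and $p_l$. The union of these sets over $l\geq2$ has
order $n_j+2n_{j-1}$. Altogether we have discarded a set of order
$n_j+2n_{j-1}+1\leq2n_j$. \pff

\begin{lemm}\label{lower}
i) Every normalized null sequence has a subsequence $(f_k)$ for which there are
$\delta>0$, $j$, and an escaping sequence $(s_k)\subset\F_j$, with
$|f_k(s_k)|\geq\delta$.

ii) Let $(f_k)$ be null in the unit ball, let $(s_k)\subset\F_j$ escape, and let
$|f_k(s_k)|\geq\delta$. After passing to a subsequence, the following holds for all
sufficiently sparse subsequences. For $j'>j$ and each $G$ of order $n_{j'}-1$ with
$\min G$ large enough, there is $z_G\in\F_{j'}$, with empty word, such that
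$f_k(z_G)\geq\delta/2R_j$ for $k\in G$. For fixed $j'$, $z_G$ escapes and tends weakly
to $0$ as $\min G\to\infty$. If the $s_k$ are terms, $R_j$ may be replaced by $1$.
\end{lemm}

\pf i) Suppose not. Then for all $j$ and $\eta>0$ there is $M$ such that, for large
$k$, $|f_k(s)|\leq\eta$ whenever $s\in\F_j$ is $j$-beyond $M$. Also there is $j$ such
that, for large $k$, $|f_k|\leq1/2$ on the unit vectors and on the terms of label
greater than $j$. By the first statement we can choose $j\leq M_0<M_1<\cdots$ so that,
for each $K$ and all large $k$, the constant sequence $f_k,\dots,f_k$ of length $K$ is
sparse. Take $K$ so that $[1,K]$ does not have order $2n_j$. Lemma \ref{pattern} i)
gives $|f_k|\leq2$ on $\F_j$. Hence $\norm{f_k}\leq1/2$, a contradiction.

ii) We may assume that $f_k(s_k)$ has constant sign, say positive, that $(s_k)$ escapes
towards $\gamma$, and that $\rho^\gamma_\tau(s_k)$ converges for $\tau\leq j$. When $f_k$
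is selected, choose a later member $s'_k$ of the sequence with
$|\rho^\gamma_\tau(s_k-s'_k)|\leq2^{-k}$ for $\tau\leq j$ and $|f_k(s_k')|\leq\delta/4$.
This is possible by (\ref{far}). Arrange that $s_1,s'_1,s_2,s'_2,\dots$ is lacunary,
with the marker $M_k$ for $s'_k$. Put $z_G=R_j^{-1}\sum_{k\in G}(s_k-s'_k)$. Its markers
form a union of three sets of $\Sc_{n_{j'}-1}$, so $z_G\in\F_{j'}$ by Lemma
\ref{concat}. The summands before $s_k$ and after $s'_k$ are negligible for $f_k$.
Weak convergence follows from Lemma \ref{germ}. \pff

A null sequence is {\em flat} if, for each $j$, $|f_k|\leq1$ on $\F_j$ for large $k$.
For a sparse sequence the word {\em flat} will mean that $|f_k|\leq1$ on
$\F_{M_{k-1}}$ for all $k$. Sufficiently sparse subsequences of flat sequences are
flat. If $(f_k)$ is flat and $|f_k(u_k)|\geq\delta>0$ for terms $u_k$, then their labels
or positions are eventually larger than any $w$ with $1/m_w\geq\delta$. If their labels
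stay bounded we could gain nothing from Lemma \ref{lower} ii) directly, so we note
the following. For $\delta\geq1/6$ no bounded label is possible, and a subsequence of
$(u_k)$ escapes. For any flat sequence with $\inf\norm{f_k}>0$, Lemma \ref{lower} i)
provides escaping chains.

\begin{lemm}\label{flat} Every subspace $F$ of $X^*$ contains a flat sequence with
$\norm{f_k}>1/6$.
\end{lemm}

\pf By diagonalization it suffices to find, for each $j$, a null sequence in $F$ with
$\norm{h_i}>1/2$ and $|h_i|\leq3$ on $\F_j$. Start with a normalized sparse null
sequence $(f_k)$ in $F$ to which Lemma \ref{lower} ii) applies, with some constant
$\delta'$ in place of $\delta/2R_j$. Put $r=2n_j+1$.

Suppose that $(h_i)$ is a null sequence in the unit ball, and that the $2^{-p}h_i$ are
successive convex combinations of the $f_k$ with supports of order $p(r+1)$. Pass to a
sparse subsequence, with integers $M'_i$ such that $M'_i\leq M_k$ for $k$ in the support
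of $h_{i+1}$. Consider its convex combinations with support of order $r$ which give
mass at most $1/m_{j+2}$ to the sets of order $r-1$. By Lemma \ref{pattern} i), those
which are far enough out are bounded by $3$ on $\F_j$. If all those far enough out have
norm greater than $1/2$, we are done. Otherwise, doubling the others gives a sequence
of the same kind for $p+1$.

The process starts with $p=0$ and must stop. Indeed, if $j'$ is large and free and
$p(r+1)<n_{j'}$, then Lemma \ref{lower} ii) gives $\norm{h_i}\geq2^p\delta'/m_{j'}$ for
large $i$, while $\log m_{j'}=o(n_{j'})$. \pff

Let $(f_k)$ be sparse and flat. A {\em $j$-average} is a functional
$g=m_j\sum\alpha_kf_k$, where $\alpha$ is a probability vector. We require that its
support have order $n_j-1$ and consist of $k$ with $M_{k-1}\geq m_{j+1}$, and that it
give mass at most $m_{j+1}^{-2}$ to each set of order $n_j-2$.

\begin{lemm}\label{average} A $j$-average $g$ satisfies $|g(v)|\leq1$ for terms of label
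$j$, and
$$\Big|g(x)-\sum_{w(v)=j}\mu_x(v)g(v)\Big|\leq20\eps_j^2\qquad(x\in\F_{j-1}).$$
In particular $|g|\leq3$ on $\F_{j-1}$, and $\norm g\leq3$.
\end{lemm}

\pf The first statement is flatness. Let $D(x)$ be the difference in the second, and
$E$ the supremum of $|D|$ on $\F_{j-1}$, which is finite. Let $s\in\F_{j-1}$. Since
$|f_k(s^{>j})|\leq j+1$, Lemma \ref{pattern} ii) gives
$|g(s^{>j})|\leq7m_j/m_{j+1}$. So $|D(s^{>j})|\leq8m_j/m_{j+1}$. A term of label $j$
has $|D|\leq2/m_j$, and a term of label $w<j$ has $|D|\leq E/m_w$. Hence
$E\leq E/2+10\cdot2^{-Aj}$. \pff

\subsection{The action of words}

A sparse sequence is {\em adapted} if it comes with finite sets
$\emptyset=\Delta_0\subset\Delta_1\subset\cdots$ of streams as follows. Let
${\cal G}_K$ consist of $f_1,\dots,f_K$ and of the functionals $g_n$, with
$j_n\leq M_K$, of the streams in $\Delta_{K-1}$. We require for each $K\geq1$:

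\smallskip
-- if $f\in{\cal G}_K$ and $u$ has index $\tau\leq M_K$ and label greater than
$M_{K+1}$, then (\ref{unif}) holds with $\Delta=\Delta_K$ and $\eta=\eta_{K+1}$;

-- distinct members of $\Delta_K$ share no label greater than $M_{K+1}$;

-- $w_0(\delta,\gamma)\leq M_{K+1}$ for $\delta,\gamma\in\Delta_K$.

\smallskip\noindent
Sufficiently sparse subsequences are adapted: choose $\Delta_K$ after $M_K$ and before
$f_{K+1}$ and $M_{K+1}$. Put $\zeta_k=2^{-M_{k-1}}$.

\begin{lemm}\label{words} Let $(f_k)$ be adapted, and let $\sigma$ be a word of length
$d\geq1$ whose threshold lies in the epoch $K^*$. There is a set of at most $4d$
{\em critical} epochs, including $K^*$, with the following property. For each interval
$H\subset[1,K^*]$ of non-critical epochs there are streams $\gamma_r$ and scalars
$\nu_r$, with $\sum|\nu_r|\leq28ca_d$, such that
$$\Big|f_k(\La_\sigma x)-\sum_r\nu_r\hat Q_{\gamma_r}f_k(x)\Big|\leq\zeta_k$$
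whenever $k\leq K$ are in $H$ and $x$ is reduced of size at most $M_K$. The $\gamma_r$
belong to $\Delta_{k-1}$ for all $k\in H$.
\end{lemm}

\pf For $r\leq d$, let $\gamma_r$ be the member of $\Delta_{K^*-2}$ containing the key
of $\La_r$, if there is one. It is unique. Let $k_r$ be least with
$\gamma_r\in\Delta_{k_r}$. The critical epochs are $K^*-1$, $K^*$, and the $k_r$ and
$k_r+1$. Fix $k\leq K$ in $H$, so that $K\leq K^*-2$. Call $r$ {\em live} if
$\gamma_r\in\Delta_{k-2}$. This does not depend on the choice of $k$ in $H$. If $r$ is
not live, no member of $\Delta_K$ contains the key of $\La_r$. Below, $r$ and $r'$ are
live, and $\eta=\eta_{K+1}$.

{\em Step 1.} For $e\geq r$ put $\lambda_{r,e}=\rho^{\gamma_r}(\La^0_{(r,e]}Y^r_1)$, so
that $|\lambda_{r,e}|\leq a_{e-r}$. We claim that, whenever $Y^r_\tau$ is defined,
\begin{equation}\label{mult}
\rho^{\gamma_r}(\La^0_{(r,e]}Y^r_\tau)=\lambda_{r,e}+O(\eta).
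\end{equation}
Let $j_{n_0}$ be the last label of $t_r$ on $\gamma_r$. Frame terms with $n>n_0$
contribute $0$. Those with $n<n_0$ are coded terms of $\gamma_r$, so
$\rho^{\gamma_r}(y_n)=\kappa$. By (C3), apart from at most $8(e-r)$ exceptions, these $n$
fall into at most $8(e-r)+1$ intervals, on each of which
$\rho^{\gamma_r}(\La^0_{(r,e]}y_n)$ is constant up to $\eps_{j_n}$. All values are
bounded by $a_{e-r}$, and the sets $A_\tau$ are interlaced. So the error in (\ref{mult})
is $O(1/L+\eps_N)$, where $N>M_{K+1}$ is the threshold of $\La_r$. This proves the claim.

Put $H_r(v)=\rho^{\gamma_r}(\La_{<r}v)=\rho^{t_r}(\La_{<r}v)$. By (\ref{val}), the first
formula of (\ref{att}), adaptedness and (\ref{mult}), we have for $f\in{\cal G}_K$,
$1\leq e\leq d$, and reduced $x$ of size at most $M_K$,
\begin{equation}\label{expand}
f(\La_{\leq e}x)=c\sum_{r\leq e}\lambda_{r,e}\sum_v\mu_x(v)\beta_{\gamma_r,i(v)}(f)H_r(v)
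+O(M_K\eta).
\end{equation}

{\em Step 2.} Define $h_1=1$ and, for $r>1$,
$$h_r=c\sum_{r'<r}\lambda_{r',r-1}h_{r'}
\big(\pi(\gamma_{r'},\gamma_r)+1_{\gamma_{r'}=\gamma_r}\big).$$
By (\ref{conv}) and $57\cdot28c\leq2$, we have $|h_r|\leq2a_{r-1}$. We show by induction
on $r$ that, for terms $v$ of label $w>M_{k-1}$ and size at most $M_K$,
\begin{equation}\label{H}
|H_r(v)-h_r\rho^{\gamma_r}(v)|\leq\sqrt{\eps_w}.
\end{equation}
Note first that if (\ref{H}) holds for all $r\leq e$, then (\ref{expand}) becomes
\begin{multline}\label{final}
f(\La_{\leq e}x)=\sum_{r\leq e}c\lambda_{r,e}h_r\hat Q_{\gamma_r}f(x)\\
+O\Big(M_{k-1}\beta^*_{M_{k-1}}(f)+\beta^*_\infty(f)\sum_{w>M_{k-1}}\sqrt{\eps_w}
+M_K\eta\Big).
\end{multline}
Now (\ref{H}) is trivial if $r=1$ or if $w$ is not a label of $\gamma_r$. Otherwise let
$g\in{\cal G}_K$ be the functional of $\gamma_r$ with label $w$. By (\ref{att}) and
(\ref{mult}),
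$$H_r(v)=\rho^{\gamma_r}(\La^0_{<r}v)
+c\sum_{r'<r,\ \gamma_{r'}=\gamma_r}\lambda_{r',r-1}H_{r'}(v)+O(\eta).$$
By (\ref{gn}), by (\ref{final}) for $f=g$ and $e=r-1$, and by Lemma \ref{proj} ii), the
first summand equals
$$c\sum_{r'<r}\lambda_{r',r-1}h_{r'}\pi(\gamma_{r'},\gamma_r)\,\rho^{\gamma_r}(v)
+O(w\eps_w).$$
With the induction hypothesis, this gives (\ref{H}) with error
$O(w\eps_w)+2c\sqrt{\eps_w}\leq\sqrt{\eps_w}$.

Finally apply (\ref{final}) with $f=f_k$ and $e=d$, and put $\nu_r=c\lambda_{r,d}h_r$.
These numbers do not depend on $k$ and $K$, and (\ref{conv}) bounds $\sum|\nu_r|$. \pff

The next result allows us to pass to approximate eigenvectors of $Q_\delta$. It is the
only place where the labels $j\equiv1\pmod3$ are used.

\begin{prop}\label{incomp} For each stream $\delta$, every subspace $F$ of $X^*$ has a
subspace on which $Q_\delta$ or $I-Q_\delta$ is compact.
\end{prop}

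\pf Write $Q=Q_\delta$ and $\La^p=\La^{\delta,p}$. If the statement fails, then by
\cite{LT}, Proposition 2.c.4, we may assume that both $Q$ and $I-Q$ are isomorphisms on
$F$. Take a seminormalized flat sequence $(f_k)$ in $F$. The classes $\F_j$, and the
property of being $j$-beyond $M$, are stable under lifts. So Lemma \ref{proj} i) and
(\ref{far}) show that $(Qf_k)$ is null and is a multiple of a flat sequence. After
scaling, we may assume that $(f_k)$, $(Qf_k)$ and $(f_k-Qf_k)$ are all flat. We pass to a
subsequence which is sufficiently sparse for all three, and for Lemma \ref{lower}
applied to $(Qf_k)$.

We obtain $\theta>0$ such that, for each large free $w$, there are $w$-averages $g$ of
$(f_k)$, arbitrarily far out, and terms $u$ of label $w$, with $Qg(u)\geq2\theta$. For
fixed $w$, both $g$ and the $w$-average $h=g-Qg$ run through null sequences. So we may
assume $\hat Qg(u)\geq\theta$. Note that $\beta_{\delta,\tau}(h)=0$ for all $\tau$. The
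term $\La^pu=(\La^p)^0u$ has label $w$, and
$$\lim_pg(\La^pu)\geq c\kappa\theta,\qquad \lim_ph(\La^pu)=0 .$$

We claim that, for each stream $\gamma$, $\lim_{p,\cal U}\hat Q_\gamma h(\La^pu)$ tends to
$0$ as the average moves out. This is clear for $\gamma=\delta$. Let
$\gamma\neq\delta$, and suppose first that $\pi=\pi(\delta,\gamma)\neq0$. For the late
coded terms $y_n$ of $\gamma$, $\La^py_n$ is a term with the same label. By Lemma
\ref{proj} we can choose $p=p(n)$ so that $h(\La^py_n)\to0$ and
$\rho^\gamma(\La^py_n)\to c\kappa^2\pi$. Lemma \ref{germ} then gives
$\beta_{\gamma,\tau}(h)=0$ for all $\tau$, so $\hat Q_\gamma h=0$.

Suppose now that $\pi=0$. Writing $Y^p_\tau$ for the averages of $\La^p$, we have
$$\hat Q_\gamma h(\La^pu)=\sum_v\mu_u(v)\Big(\beta_{\gamma,i(v)}(h)
\rho^\gamma((\La^p)^0v)+c\rho^\delta(v)\hat Q_\gamma h(Y^p_{i(v)})\Big).$$
For a late coded term $y_n$ of $\delta$, $c\kappa\hat Q_\gamma h(y_n)$ is a limit of
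values of $h$ on terms with the same label. By Lemma \ref{germ} it tends to $0$ as
$n\to\infty$ with $\iota(n)$ fixed. So the second part tends to $0$ with $p$. By Lemma
\ref{proj} ii), the limit of the first part is at most
$2w_0\beta^*_{w_0}(h)+2\sum_{w'}\eps_{w'}\beta^*_{w'}(h)$ in modulus. This proves the
claim.

We can therefore choose inductively $w_l$-averages $g_l$ and $h_l=g_l-Qg_l$, terms $u_l$
of free label $w_l$, and new integers $M_l$, such that

\smallskip
-- $(h_l/3)$ is sparse, flat and adapted, and $M_{l-1}<w_l\leq\size u_l\leq M_l$;

-- $E_{w_l}=\{u_1,\dots,u_{l-1}\}$ and $g_l(u_l)\geq c\kappa\theta/2$;

-- $|h_l(u_l)|\leq\zeta_l$ and $|\hat Q_\gamma h_l(u_l)|\leq\zeta_l$ for
$\gamma\in\Delta_{l-1}$.

\smallskip
Let $j\equiv1\pmod3$ be large. Let $h=m_j\sum\alpha_lh_l$ be three times a $j$-average,
and put $g=m_j\sum\alpha_lg_l\in F$, so that $h=g-Qg$. If $s\in\F_j$ consists of terms
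with labels greater than $j$ and different from $w_l$, where $\alpha_l\neq0$, then Lemma
\ref{average} gives
\begin{equation}\label{miss}
|g_l(s)|,\ |h_l(s)|\leq20\eps_{w_l}^2+\sum_{w>j}2/m_w\leq\eps_j .
\end{equation}
Evaluating $g$ on the term $\langle j,\sum_{\alpha_l\neq0}u_l\rangle$, we get
$\norm g\geq c\kappa\theta/2-\eps_j$.

Now let $v=\langle j,s\rangle$ be any term of label $j$, with
$s=\La_\sigma\sum\theta_iu'_i$. Let $l^*$ be the largest $l$, if any, for which $w_l$ is
the label of some $u'_i$. All earlier $u_i'$ lie in $E_{w_{l^*}}$. So for $l\neq l^*$,
either $u_l$ is one of the $u'_i$ or no $u'_i$ has label $w_l$. By (\ref{miss}),
$|h_l(s)|\leq\eps_j+|h_l(\La_\sigma u_l)|$, the last summand being present only in the
first case.

That summand is at most $10\eps_j$ if $\sigma$ is empty, and by Lemma \ref{words} also if
$l$ is not critical. Let $l_0$ be the first $l$ for which it is larger. By Lemma
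\ref{basic} iii), $\sigma$ has length less than $\phi(M_{l_0})$. So there are fewer than
$M_{l_0+1}$ critical epochs. Thus $|h_l(s)|\leq11\eps_j$ outside a set of order $2$, and
$|h(v)|\leq C\eps_j$. By Lemma \ref{average}, $\norm h\leq C\eps_j$. For large $j$ this
contradicts the assumption that $I-Q$ is an isomorphism on $F$. \pff

\subsection{Streams in a given subspace}

\begin{prop}\label{stream} For every subspace $F$ of $X^*$ there are a stream
$(N_0,(j_n,y_n,g_n,N_n)_n)$ and functionals $g'_n\in F$ such that $g'_n$ vanishes on
$[1,N_{n-1}]$, and
$$\norm{g_n-g'_n}\leq\eps_{j_n}^2,\qquad g'_n(y_n)=\kappa,\qquad
\sum_{m<n}|g'_m(y_n)|\leq2^{-n}\kappa .$$
\end{prop}

\pf Each functional is killed by all but countably many $Q_\gamma$. Use Proposition
\ref{incomp} and Lemma \ref{flat} in a decreasing sequence of subspaces, treating in turn
the streams which do not kill the functionals already chosen. We obtain a flat sequence
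$(f_k)$ in $F$, with $\norm{f_k}>1/6$ and $f_k$ vanishing on $[1,k]$, such that for every
stream $\gamma$
$$\norm{Q_\gamma f_k-\lambda_\gamma f_k}\to0\quad\text{for some }
\lambda_\gamma\in\{0,1\}.$$
Choose terms $u_k$ with $|f_k(u_k)|>1/6$. We may assume that they escape in some
$\F_{N_0}$. Pass to a sufficiently sparse subsequence. It is flat and adapted, Lemma
\ref{lower} ii) holds with the constant $1/12$ for all $j'>N_0$, and
$\norm{Q_\gamma f_k-\lambda_\gamma f_k}\leq\zeta_k$ for $\gamma\in\Delta_{k-1}$.

Let $j\equiv0\pmod3$. Until further notice we consider only $k$ with
$M_{k-1}\geq m_{j+1}$, and we put $\xi=2/m_{j+1}$. In the situation of Lemma \ref{words},
(\ref{hat}) gives, for $x\in\F_j$ of size at most $M_K$,
\begin{equation}\label{eigen}
|f_k(\La_\sigma x)-\lambda f_k(x)|\leq Cm_{j+2}\zeta_k\leq\xi .
\end{equation}
Here $\lambda=\sum\nu_r\lambda_{\gamma_r}$ depends only on $\sigma$ and $H$, and
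$|\lambda|\leq28ca_d$.

\smallskip
{\em Claim. If $g$ is a $j$-average and $v$ is a term of label $j$, then
$|g(v)|\leq a_{d(v)}+5\xi$.}

\smallskip
Write $v=\langle j,s\rangle$ and $s=\La_\sigma z$. We may assume $d=d(v)\geq1$. Call $k$
{\em bad} if $|f_k(s)|>a_d+4\xi$. Since $|f_k(s)|\leq1$, it suffices to show that the bad
$k$ form a set of order $n_j-2$. All labels in $s$ exceed $j$. So if $s\in\F_{j-1}$, Lemma
\ref{pattern} ii) applies. Otherwise $z=\sum\theta_ls_l$ is balanced. By the last statement
of that lemma, the bad $k>K^*$ form a set of order $1$.

For $k<K^*$, let $z^k\in\F_j$ be the sum $z$ stopped at the first marker greater than $M_k$,
or the whole sum if there is none. Put $P_k=\max(M_k,\size z^k)$. Then
$|f_k(s)-f_k(\La_\sigma z^k)|\leq\eta_k$. Say that an epoch $K$ {\em catches} $k$ if it meets
$(M_{k-1},P_k]$. By (\ref{eigen}), every bad $k<K^*$ is caught by a critical epoch.

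For all the $k<K$ caught by a given $K$, the sum $z^k$ ends with the same summand
$\theta_ls_l$, where $p_l$ is the first marker greater than $M_{K-1}$. For all these $k$ but
the least, $p_{l-1}\leq M_{k-1}$. So by (\ref{early}), $f_k(s)$ differs negligibly from
$\theta_lf_k(\La_\sigma s_l)$. As $\La_\sigma s_l\in\F_{j-1}$, Lemma \ref{pattern} ii) shows
that the bad $k$ caught by $K$ form a set of order $2n_{j-1}+1$.

Let $k_0<K^*$ be the least bad $k$, and let $K_0$ be the epoch of $P_{k_0}$. By Lemma
\ref{basic} iii), $d<\phi(P_{k_0})$. The bad $k<K^*$ with $k\leq K_0$ are caught by $K_0$.
The others have $M_k\geq4d$ and are caught by one of at most $4d$ epochs. So the set of all
bad $k$ has order $2n_{j-1}+3\leq n_j-2$. This proves the claim.

\smallskip
We now build the stream, starting from the code $(N_0)$. Suppose that a code $t$ of length
$n-1$ has been built from functionals $g_m,g'_m\in X^*$, $m<n$. Put $j=j_n=\#t$. Choose a
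$j$-average $g$, with support $G$, and put $y_n=\langle j,z_G\rangle$. If $\min G$ is large
enough, then $y_n$ is a term, $g(y_n)\geq1/12$, $g$ vanishes on $[1,N_{n-1}]$, the epochs of
$G$ lie beyond $j$, and
$$\sum_{m<n}\big(|g_m(y_n)|+|g'_m(y_n)|\big)\leq2^{-n}\kappa .$$
Put $g'_n=\kappa g/g(y_n)$. Choose $g_n\in\Q^{\N}$ within $\eps_j^2$ of $g'_n$ in the $\ell_1$
norm, vanishing on $[1,N_{n-1}]$ and with $g_n(y_n)=\kappa$. Choose $N_n$ larger than
$\size y_n$ and $M_{\max G}$. We check that the resulting array $t'$ of length $n$ is a code.
Put $j_{n+1}=\#t'$.

(C1) is clear. By the claim, $|g_m(v)-\rho^{t'}(v)|\leq C\eps_{j_m}^2$ for $m\leq n$ and all
terms $v$ of label $j_m$ and size at most $N_n$. Together with Lemma \ref{average}, this
gives (C2).

For (C3), fix a word $\sigma$ of length $d$. The {\em period} of $m\leq n$ is the set of
epochs meeting $[j_m,j_{m+1}]$. It contains the support of the $m$-th average, and each epoch
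belongs to at most two periods. Declare $j_m$ a cut if the period of $m$ contains a critical
epoch. There are at most $8d$ cuts. Let $I$ be an interval without cuts. The periods of the
$m$ with $j_m\in I$ form an interval $H$ of non-critical epochs.

Let $v=\langle j_m,s\rangle$ be in the domain of $\sigma$, with label and size in $I$. Then
$H$ contains the epoch of $\size v$, so it lies before $K^*$. Hence (\ref{eigen}) applies
with $x=s$, for all $k$ in the support of the $m$-th average, and with $\lambda$ depending
only on $I$. Averaging gives
$$|g_m(\La^0_\sigma v)-\lambda g_m(v)|\leq C\eps_{j_m}^2 .$$
Replacing $g_m$ by $\rho^{t'}$ changes this by $O(\eps_{j_m}^2)$. So (C3) holds. \pff

\subsection{End of the proof}

Let $F$ be a subspace of $X^*$, and let $\gamma$ and $(g'_n)$ be given by Proposition
\ref{stream}. Fix $\tau$ and $r$, and let $\rho$ be $\rho^\gamma_\tau$ with only the labels up
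to $j_r$ counted. For a term $x$, Lemma \ref{Rbound} gives
$$\Big|\sum_v\mu_x(v)\rho(v)\Big|
=\Big|\rho(x)+\sum_{v=\langle w,s\rangle}\mu_x(v)\frac{\rho(s)}{m_w}\Big|
\leq1+2\sum_w\frac{R_w}{m_w}\leq2 .$$
By (C2), the partial sums of
$$b_\tau=\sum_{\iota(n)=\tau}g'_n$$
are therefore bounded. So $b_\tau$ belongs to the weak$^*$ closure of $F$.

Suppose that $f\in X^*$ has the form $f=\sum\xi_ng'_n$ coordinatewise. Then
$$f(y_n)=\kappa\xi_n+\sum_{m<n}\xi_mg'_m(y_n).$$
So each $\xi_n$ is a weak$^*$ continuous function of $f$, and the functionals of this form
make up a weak$^*$ closed space. Moreover $(\xi_n)$ is bounded, and
$\beta_{\gamma,\tau}(f)=\lim_{\iota(n)=\tau}\xi_n$.

\medskip
{\em Proof of ii).} Let $F$ be weak$^*$ closed. Let $F_1$ consist of the $f\in F$ of the above
form for which $\xi_n$ depends only on $\iota(n)$. Let $F_2$ consist of those for which
$\xi_n=0$ unless $n$ is the least element of $\iota^{-1}(\iota(n))$. Both spaces are weak$^*$
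closed. They are infinite dimensional, since $F_1$ contains all the $b_\tau$ and $F_2$ contains
infinitely many $g'_n$.

Let $f_1\in F_1$, $f_2\in F_2$ and $f=f_1+f_2$. The coefficients of $f_1$ are the numbers
$\beta_{\gamma,\iota(n)}(f)$. Hence
$$\norm{f_1}\leq\norm{Q_\gamma f}+\beta^*_\infty(f)\sum_n\norm{g_n-g'_n}
\leq(\norm{Q_\gamma}+\kappa^{-1})\norm f .$$
So $F_1+F_2$ is a topological direct sum, and the quotient of $X$ whose dual is $F$ has a
decomposable quotient.

\medskip
{\em Proof of i).} No subspace $F$ of $X^*$ is reflexive. Indeed, otherwise the partial sums of
$b_1$ would converge weakly to $b_1$. But $\beta_{\gamma,1}$ vanishes on them and equals $1$ at
$b_1$.

Nor does $X^*$ contain $\ell_1$. In a copy of $\ell_1$, a sequence given by Lemma \ref{flat}
would have a subsequence equivalent to the basis of $\ell_1$. By Lemma \ref{average}, this
subsequence has convex combinations of norm at most $3/m_j$ for every $j$, which is impossible.

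A dual space which contains $c_0$ contains $\ell_\infty$ (\cite{LT}, Proposition 2.e.8), so
$X^*$ does not contain $c_0$ either. By James' theorem, a space with an unconditional basis is
reflexive or contains $c_0$ or $\ell_1$ (\cite{LT}, Theorem 1.c.12). So $X^*$ contains no
unconditional basic sequence. Theorem \ref{main} is proved. \pff

\section{Remarks and open questions}

\paragraph{Remark 16} Both properties in Theorem \ref{main} pass to quotients. So by \cite{JR}
there is an example with a basis. By Proposition \ref{positive}, every quotient of $X$ has
non-separable dual and contains the spaces $\ell_1^n$ uniformly. By Theorem \ref{gowers}, every
subspace of $X^*$ contains an HI subspace, but the weak$^*$ closure of that subspace is never HI.

\paragraph{Question 17} Does every Banach space have a quotient of a subspace which has an
unconditional basis or has no decomposable quotient of a subspace? This is Ferenczi's question,
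and we leave it open. Our proof chooses the vectors $y_n$ freely in $X$. To treat a quotient
$Y/Z$ in the same way, they would have to be found in $Y$. The estimates above do not provide
this.

\paragraph{Question 18} Does $X$ have an HI quotient? An HI space may have decomposable
quotients, so Theorem \ref{main} does not decide the question of Argyros and Beanland in the form
in which they state it. It does show that an HI quotient cannot always be chosen so that its own
quotients remain indecomposable.

\end{document}
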